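\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cn}{\leftrightarrow}
\newcommand{\nc}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}

\title{\bfseries The two-dimensional random-cluster model for $q<1$:\\
the self-dual point and the forest limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random-cluster model on the square lattice with cluster-weight $q<1$, where the FKG inequality fails. We prove that the infinite-volume measure is unique for every $p$, and that primal and dual infinite clusters never coexist. At the self-dual point there is no infinite cluster and the susceptibility is infinite. We also show that, as $q\to0$, any critical value of $p$ tends to $0$ while being much larger than $q$. This is deduced from exponential decay of connectivities for the planar arboreal gas at every inverse temperature. We do not prove that the self-dual point is the only critical point.
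\end{abstract}

\section*{Introduction}

The random-cluster model of Fortuin and Kasteleyn \cite{FK} gives a set $\omega$ of open edges of a finite graph $(V,E)$ a probability proportional to
$$p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{k(\omega)},$$
where $k(\omega)$ is the number of clusters. For $q\geq1$, Beffara and Duminil-Copin \cite{BD} proved that the model on $\Z^2$ has a sharp phase transition at the self-dual point
$$p_{sd}(q)=\frac{\sqrt q}{1+\sqrt q}.$$
They left open the case $q<1$, where the same statement is conjectured. Positive association fails in this range, and the usual construction of infinite-volume measures fails with it. Monotonicity in $p$ is not known either.

Theorem~\ref{thm:unique} below provides a canonical measure $\phi_{p,q}$ on $\Z^2$ for $q<1$. Write $\theta(p)=\phi_{p,q}(0\cn\infty)$, and call $p$ \emph{sub-critical} if $\phi_{p,q}(0\cn x)$ decays exponentially in $|x|$. In the absence of monotonicity there are two natural thresholds,
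$$p_c^-(q)=\inf\{p: p\text{ is not sub-critical}\},\qquad p_c^+(q)=\sup\{p:\theta(p)=0\}.$$
For $q\geq1$ both equal $p_{sd}$ by \cite{BD}. Our main result concerns the remaining values of $q$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Let $0<q<1$. Then $\theta(p_{sd})=0$ and $\sum_x\phi_{p_{sd},q}(0\cn x)=\infty$. In particular,
$$p_c^-(q)\leq\frac{\sqrt q}{1+\sqrt q}\leq p_c^+(q).$$
\item[(ii)] As $q\to0$, we have $p_c^+(q)\to0$ and $p_c^-(q)/q\to\infty$.
\end{enumerate}
\end{theorem}

Thus, if the transition is sharp, it takes place at $p_{sd}$.

Comparison with Bernoulli percolation confines both thresholds to $[q/(1+q),1/2]$, and Beffara, Faipeur and Oke \cite{BFO} showed that both ends can be moved slightly inwards. Part (ii) shows that neither classical bound has the right order of magnitude. Concerning the self-dual point, Klausen and Kravitz \cite{KK} proved non-coexistence in the half-plane, as a substitute for the missing inequality $p_c\geq p_{sd}$. Glazman and Lammers \cite[Remark 2.8]{GL} constructed one self-dual Gibbs measure without percolation, but did not identify it with the free or wired limit. Convergence of the self-dual Dobrushin interface to SLE is proved in the preprint \cite{OAI}.

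Uniqueness of the infinite-volume measure was known for $p$ outside the above interval, and slightly inside it \cite{Grimmett,BFO}. We obtain it everywhere. Below, $p^\star$ is the dual parameter.

\begin{theorem}\label{thm:unique}
Let $0<q<1$ and $0<p<1$. As $n\to\infty$, the random-cluster measures on $[-n,n]^2$ with arbitrary planar boundary conditions converge to a single measure $\phi_{p,q}$. It is invariant under the symmetries of $\Z^2$, its dual is $\phi_{p^\star,q}$, and
$$\theta(p)\,\theta(p^\star)=0.$$
\end{theorem}

When $q\to0$ with $p/q\to\beta$, the model becomes the \emph{arboreal gas}, in which a spanning forest $\omega$ has weight $\beta^{|\omega|}$. Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} proved that on $\Z^2$ its connection probabilities decay at least polynomially. Exponential decay for all $\beta$ is the analogue of the mass gap for the $O(n)$ models with $n\geq3$, which was recently obtained in \cite{OAIOn}. To our knowledge it was open for forests.

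\begin{theorem}\label{thm:forest}
Let $0<\beta<\infty$. The arboreal gases on $[-n,n]^2$ with arbitrary boundary conditions converge to a single measure $\P_\beta$. There exist $c,C\in(0,\infty)$, depending on $\beta$, such that for all $x,y\in\Z^2$,
$$\P_\beta(x\cn y)\leq Ce^{-c|x-y|}.$$
\end{theorem}

\bigskip

The proofs have three ingredients. The first is that wiring more vertices to a root makes connection to that root more likely, even for $q<1$. This rests on writing the partition function as a polymer gas with negative activities, to which the argument of Shearer \cite{Shearer,SS} applies. That representation, and the resulting negative correlation of edges sharing a vertex, appear in \cite{OAI} and \cite{tree}. We claim no novelty for comparisons of this type, but we prove the precise forms that we use. They yield a square-root trick and a finite-size criterion for exponential decay.

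The second ingredient is a sum rule for planar forests: the expected sum of the squared diameters of all trees is at most a constant times the volume. In a scale-invariant state every scale would contribute a positive amount to this sum, so the arboreal gas cannot be critical. This is the main new idea of the paper.

The third is a concentration inequality for Lorentzian polynomials \cite{BH,CGM}, which identifies the spatial averages of the free and wired measures. The passage from concentration to uniqueness is in the spirit of \cite{CR}. It lets us run a version of Zhang's argument (see \cite[Theorem 6.17]{Grimmett}), with the primal estimate coming from wired boxes and the dual estimate from free ones.

\bigskip

The full conjecture is that $p_c^-=p_c^+$, and we do not prove this for any $q<1$. Our comparisons only allow changes next to the root, whereas varying $p$ changes every edge. We also do not obtain the conjectured order $\sqrt q$ in Theorem~\ref{thm:main}(ii).

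Section~\ref{sec:basic} fixes notation and states the results we borrow. Section~\ref{sec:comparison} contains the comparison inequalities, and Section~\ref{sec:forest} the sum rule and the proof of Theorem~\ref{thm:forest}. Theorems~\ref{thm:main} and~\ref{thm:unique} are proved in Section~\ref{sec:proofs}.

\section{Basic features of the model}\label{sec:basic}

\paragraph{Definition of the model.}
Graphs are finite and may have loops and multiple edges. Let $p,q\in(0,1)$, and put
$$v=\frac p{1-p},\qquad t=1-q.$$
The random-cluster measure on $G=(V,E)$ is $\phi_G(\omega)\propto v^{|\omega|}q^{k(\omega)}$. For $A\subset V$, we write $G/A$ for the graph in which the vertices of $A$ are identified, or \emph{wired}. The deletion and contraction of an edge $e$ are $G\setminus e$ and $G/e$.

Conditioning on the states of some edges gives the random-cluster measure of the graph with the closed ones deleted and the open ones contracted. Loops are independent of all other edges. Identifying two vertices multiplies the probability of each configuration by a factor in $[q,1/q]$. For an edge $e=xy$,
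\begin{equation}\label{eq:edge}
\frac{\phi_G(e\text{ open})}{\phi_G(e\text{ closed})}=v\Big(1+\frac tq\,\phi_{G\setminus e}(x\nc y)\Big).
\end{equation}
In particular the model has \emph{finite energy}: the conditional probability that an edge is open, given any other edges, stays away from $0$ and $1$.

\paragraph{Boxes and boundary conditions.}
Let $|\cdot|$ be the supremum norm, $\La_n(x)=\{y\in\Z^2:|y-x|\leq n\}$, $\La_n=\La_n(0)$ and $\partial\La_n=\La_n\setminus\La_{n-1}$. A boundary condition is a partition of $\partial\La_n$ whose classes are wired. It is \emph{planar} if it is non-crossing, as is any boundary condition induced by a configuration outside the box. The free and wired measures on $\La_n$ are $\phi_n^0$ and $\phi_n^1$.

We say that $G$ \emph{contains} $\La_n(x)$ if $\La_{n-1}(x)\subset V$ and wiring together all other vertices of $G$ produces, up to loops, the wired box $\La_n(x)$. Set
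$$\theta_n=\phi^1_n(0\cn\partial\La_n),\qquad a_n=\phi_{2n}^1(\La_n\cn\partial\La_{2n}).$$

\paragraph{Planar duality.}
Declare a dual edge open when it crosses a closed edge. The dual of the model on a connected plane graph is the model on the dual graph with the same $q$ and with $v^\star=q/v$. This defines $p^\star$, and $p^\star=p$ exactly when $p=p_{sd}$. The dual of a free box is a wired box. With any planar boundary condition, the dual of $\La_n$ contains the box $\La_n((\frac12,\frac12))$ of the dual lattice.

\paragraph{The arboreal gas.}
With $v=\beta q$, the weight of $\omega$ is proportional to $\beta^{|\omega|}q^{|\omega|-|V|+k(\omega)}$. The exponent of $q$ is non-negative and vanishes exactly on forests. So on a fixed graph all probabilities are continuous in $(\beta,q)\in[0,\infty)\times[0,1)$, and $q=0$ is the arboreal gas.

\paragraph{Uniqueness of the infinite cluster.}
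By the theorem of Burton and Keane \cite{BK}, a translation-invariant measure $\mu$ with finite energy on the edges of $\Z^2$ has almost surely at most one infinite cluster. If $\rho=\mu(0\cn\infty)$, then
\begin{equation}\label{eq:BK}
\mu(0\cn y)\geq\mu(0\cn\infty,\ y\cn\infty)\geq\rho^2/2\qquad\text{for infinitely many }y.
\end{equation}
The second inequality follows from Cauchy--Schwarz, applied to the number of vertices of a large box that lie in an infinite cluster.

\paragraph{Concentration.}
Suppose that $G$ has $N$ edges and that $f$ changes by at most $b$ when one edge is switched. Then
\begin{equation}\label{eq:conc}
\phi_G\big(|f-\phi_G(f)|\geq s\big)\leq2\exp\big(-s^2/(8Nb^2)\big).
\end{equation}
This combines two published results. First, for $q\leq1$ the polynomial
$$\sum_\omega q^{k(\omega)}v^{|\omega|}\,w_0^{N-|\omega|}\prod_{e\in\omega}w_e$$
is Lorentzian \cite[Theorems 4.10 and 2.10]{BH}. So is its polarization in $w_0$, which is therefore strongly log-concave \cite[Proposition 3.1 and Theorem 2.30]{BH}. The polarization generates the law of the $N$-element set formed by $\omega$ and a uniform subset of $\{1,\dots,N\}$ of size $N-|\omega|$.

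Second, under a strongly log-concave law on $N$-element sets, a function that changes by at most $c$ when one element is exchanged deviates from its mean by $s$ with probability at most $2\exp(-s^2/(2Nc^2))$ \cite[Corollary 2 and Section 5]{CGM}. An exchange switches at most two edges, so we may take $c=2b$.

\section{Comparison between boundary conditions for $q<1$}\label{sec:comparison}

The following statement replaces the usual stochastic ordering of boundary conditions.

\begin{theorem}\label{thm:wiring}
Let $r\in V$ and $S\subset V\setminus\{r\}$, and let $A$ be an event depending only on edges with both endpoints in $S$. For every $B\subset V$,
$$\phi_{G/(B\cup\{r\})}(A,\ S\nc r)\leq\phi_G(A,\ S\nc r).$$
\end{theorem}

We may assume that $G$ has no loops. Let $\E$ refer to Bernoulli percolation of parameter $p$ on $G$. For $D\subset V\setminus\{r\}$, let $k_D$ be the number of clusters contained in $D$, and put $Z(D)=\E[q^{k_D}]>0$. The measure $\phi_{G/(V\setminus D)}$ has density $q^{k_D}/Z(D)$ with respect to Bernoulli percolation.

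\begin{lemma}\label{lem:polymer}
There are numbers $c(C)\geq0$, depending on $S$ and $A$ but not on $D$, such that
$$\E\big[q^{k_D};\,A,\ S\nc V\setminus D\big]=\sum_{S\subset C\subset D}c(C)\,Z(D\setminus C).$$
\end{lemma}

\begin{proof}
Write the weight $q$ of each cluster contained in $D$ and avoiding $S$ as $1+(-t)$, and expand the product. Let $N$ be the union of the clusters that meet $S$ or receive the factor $-t$. Denote by $E(N)$ the set of edges with both endpoints in $N$, and by $\deg N$ the sum of the degrees in $G$ of the vertices of $N$. Since $\deg N-|E(N)|$ edges touch $N$, the left-hand side equals
$$\sum_{S\subset N\subset D}(1+v)^{|E(N)|-\deg N}\sum_{\omega\subset E(N)}v^{|\omega|}\,\one_A\,q^{i(\omega)}(-t)^{j(\omega)}.$$
Here $i(\omega)$ and $j(\omega)$ count the clusters of $(N,\omega)$ that meet and avoid $S$, respectively. Using
$$(1+v)^{|E(N)|}v^{|\omega|}=(1+v)^{|\omega|}\sum_{\omega\subset H\subset E(N)}v^{|H|},$$
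we rewrite this as
\begin{equation}\label{eq:expansion}
\sum_{S\subset N\subset D}\ \sum_{H\subset E(N)}(1+v)^{-\deg N}v^{|H|}W(N,H),\qquad
W(N,H)=\sum_{\omega\subset H}(1+v)^{|\omega|}\,\one_A\,q^{i(\omega)}(-t)^{j(\omega)}.
\end{equation}
For $S=\emptyset$ and trivial $A$, the same formula computes $Z(D)$.

Split $(N,H)$ into the union $(C,H')$ of its components meeting $S$, and the rest. The summand in \eqref{eq:expansion} factorizes. The rest is an arbitrary subgraph on a subset of $D\setminus C$, so it sums to $Z(D\setminus C)$. This gives the formula, with $c(C)$ a positive combination of terms $W(C,H')$ in which every component of $(C,H')$ meets $S$.

It remains to see that these terms are non-negative. We prove more generally that, if every component of a graph $H$ meets $S$, then
$$W_H:=\sum_{\omega\subset H}(1+v)^{|\omega|}f(\omega)(-t)^{j(\omega)}\geq0$$
for any $f\geq0$ depending only on the edges inside $S$ and on the partition of $S$ induced by $\omega$. We use induction on the number of edges.

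If no edge has exactly one endpoint in $S$, then all vertices lie in $S$ and $j=0$. Otherwise let $e$ be such an edge. Then $W_H=(1+v)W_{H/e}+W_{H\setminus e}$, and $W_{H/e}\geq0$ by induction. If every component of $H\setminus e$ meets $S$, then also $W_{H\setminus e}\geq0$. If not, $e$ is a bridge leading to a component that avoids $S$. Opening it leaves $f$ unchanged and lowers $j$ by one, so $W_H=(1+v-t)W_{H/e}\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wiring}]
Let $u\in D$. Then $k_D-k_{D\setminus u}$ is the indicator that the cluster of $u$ is contained in $D$. Lemma~\ref{lem:polymer} with $S=\{u\}$ gives numbers $c_u(C)\geq0$, independent of $D$, with
$$Z(D\setminus u)-Z(D)=\frac tq\,\E\big[q^{k_D};\,u\nc V\setminus D\big]=\sum_{u\in C\subset D}c_u(C)Z(D\setminus C).$$
We claim that
\begin{equation}\label{eq:shearer}
\frac{Z(D'\setminus u)}{Z(D')}\leq\frac{Z(D\setminus u)}{Z(D)}\qquad\text{for }u\in D'\subset D.
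\end{equation}
Argue by induction on $|D|$, starting from
$$\frac{Z(D)}{Z(D\setminus u)}=1-\sum_{u\in C\subset D}c_u(C)\frac{Z(D\setminus C)}{Z(D\setminus u)}.$$
Removing the vertices of $C\setminus u$ one at a time writes each ratio on the right as a product of ratios of the type \eqref{eq:shearer}, for subsets of $D\setminus u$. By induction, replacing $D$ by $D'$ can only decrease the terms with $C\subset D'$. It also removes the other terms, which are non-negative. This proves \eqref{eq:shearer}.

By the same telescoping, $Z(D\setminus C)/Z(D)$ is non-decreasing in $D\supset C$. Lemma~\ref{lem:polymer} now shows that
$$\phi_{G/(V\setminus D)}(A,\ S\nc r)=\sum_{S\subset C\subset D}c(C)\frac{Z(D\setminus C)}{Z(D)}$$
is non-decreasing in $D$.
\end{proof}

We record some direct consequences. Let $e$ be an edge at $r$. Theorem~\ref{thm:wiring} applied to $G\setminus e$, together with \eqref{eq:edge}, gives
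\begin{equation}\label{eq:rootedge}
\phi_{G/e}(S\nc r)\leq\phi_{G\setminus e}(S\nc r),\qquad
\phi_{G/(B\cup\{r\})}(e\text{ open})\leq\phi_G(e\text{ open}).
\end{equation}
If $G$ contains $\La_n$, $S\subset\La_{n-1}$ and $r\notin\La_{n-1}$, then
\begin{equation}\label{eq:box}
\phi_G(A,\ S\nc r)\geq\phi^1_n(A,\ S\nc\partial\La_n),
\end{equation}
and likewise for translated boxes. In particular, $\theta_n$ decreases to a limit $\theta_\infty=\theta_\infty(p)$, and
\begin{equation}\label{eq:twopoint}
\phi_G(0\cn y)\leq\theta_n\qquad\text{if $G$ contains $\La_n$ and }y\notin\La_{n-1}.
\end{equation}

For disjoint sets $A,B$ of vertices, define
$$\pi_G(A,B)=\phi_{G/A/B}(A\cn B),\qquad
\sigma_G(A,B)=\phi_{G/(A\cup B)}(\text{no open path of $G$ joins $A$ to $B$}).$$
Set $\pi=1$ and $\sigma=0$ if the sets intersect. Counting clusters gives $1-\pi=q\sigma/(1-t\sigma)$, and hence $q\sigma\leq1-\pi$. By Theorem~\ref{thm:wiring}, $\pi_G$ is non-decreasing and $\sigma_G$ is non-increasing in each of the two sets.

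\begin{lemma}\label{lem:three}
For a vertex $r$ and sets of vertices $S,S',A,B$:
\begin{enumerate}
\item[(a)] $\phi_G(S\cup S'\nc r)\geq\phi_G(S\nc r)\,\phi_G(S'\nc r)$;
\item[(b)] $\sigma_G(r,S\cup S')\geq\sigma_G(r,S)\,\sigma_G(r,S')$;
\item[(c)] $\phi_{G/A}(A\cn B)\leq\phi_G(A\cn B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of edges.

For (a) and (b), let $u(S)$ stand for $\phi_G(S\nc r)$ or $\sigma_G(r,S)$. There is nothing to prove if $r\in S\cup S'$ or if no edge leaves $r$. Otherwise take a non-loop edge $e$ at $r$, and let $u_1(S)\leq u_0(S)$ be the corresponding quantities for $G/e$ and $G\setminus e$. Then
$$u(S)=\alpha_Su_1(S)+(1-\alpha_S)u_0(S),$$
where $\alpha_S$ is the probability that $e$ is open, under $\phi_G$ in case (a) and under $\phi_{G/(S\cup\{r\})}$ in case (b). In both cases $\alpha:=\alpha_{S\cup S'}\leq\min\{\alpha_S,\alpha_{S'}\}$, by \eqref{eq:rootedge}. The induction hypothesis and Chebyshev's sum inequality give
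\begin{align*}
u(S\cup S')&\geq\alpha u_1(S)u_1(S')+(1-\alpha)u_0(S)u_0(S')\\
&\geq\big[\alpha u_1(S)+(1-\alpha)u_0(S)\big]\big[\alpha u_1(S')+(1-\alpha)u_0(S')\big]\geq u(S)u(S').
\end{align*}

For (c), equality holds if no edge leaves $A$. Otherwise let $e$ be such an edge. Let $u_1$ and $u_0$ be the probabilities of $A\cn B$ in $(G/e)/A$ and $(G\setminus e)/A$. Let $\alpha$ and $\alpha'$ be the probabilities that $e$ is open in $G$ and $G/A$. By \eqref{eq:rootedge}, $u_1\geq u_0$ and $\alpha\geq\alpha'$. By induction,
$$\phi_G(A\cn B)\geq\alpha u_1+(1-\alpha)u_0\geq\alpha'u_1+(1-\alpha')u_0=\phi_{G/A}(A\cn B).\qedhere$$
\end{proof}

By continuity, \eqref{eq:box}, \eqref{eq:twopoint} and Lemma~\ref{lem:three}(c) also hold for the arboreal gas. The next two lemmas apply to both models. The first is a rescaling argument of a kind familiar from percolation \cite{Kesten}.

\begin{lemma}\label{lem:criterion}
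If $a_n<1/36$ for some $n\geq1$, then $\theta_m$ decays exponentially in $m$.
\end{lemma}

\begin{proof}
Work under $\phi^1_{4n}$. The event $F=\{\La_{3n}\cn\partial\La_{4n}\}$ is determined by the edges with no endpoint in $\La_{3n-1}$. Cover $\La_{3n}$ by the nine boxes $\La_n(x)$ with $x\in\{-2n,0,2n\}^2$. Then \eqref{eq:box} gives $\phi^1_{4n}(F)\leq9a_n$.

After conditioning on those edges, the graph still contains $\La_{2n}(x)$ for $x\in\{-n,n\}^2$, and the four corresponding boxes $\La_n(x)$ cover $\La_{2n}$. By \eqref{eq:box}, the conditional probability that $\La_{2n}$ is connected to the wired boundary is at most $4a_n$. It is zero outside $F$. Hence $a_{2n}\leq36a_n^2$, and this inequality passes to the forest limit.

Iterating, $\theta_{2^{k+1}n}\leq a_{2^kn}\leq(36a_n)^{2^k}$. We conclude by monotonicity of $\theta_m$.
\end{proof}

\begin{lemma}\label{lem:limit}
If $\theta_\infty=0$, there is a measure $\phi$ on $\Z^2$ such that $\phi_{G_n}\to\phi$ whenever $G_n$ contains $\La_n$. It is invariant under the symmetries of $\Z^2$, and $\phi(x\cn y)\leq\theta_{|x-y|}$ for $x\neq y$.
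\end{lemma}

\begin{proof}
Let $A$ depend on the edges inside $\La_m$, and let $G$ contain $\La_n$ with $n>m$. By \eqref{eq:box} and a union bound,
$$\phi_G(A)\geq\phi^1_n(A)-\phi^1_n(\La_m\cn\partial\La_n)\geq\phi^1_n(A)-|\La_m|\,\theta_{n-m}.$$
The same holds for the complement of $A$, so $|\phi_G(A)-\phi_n^1(A)|\leq|\La_m|\theta_{n-m}$. This gives convergence to a limit that does not depend on the sequence, and hence invariance. The last assertion follows from \eqref{eq:twopoint}.
\end{proof}

\section{A sum rule for planar forests}\label{sec:forest}

In this section $\P$ and $\E$ refer to the arboreal gas with parameter $\beta$ on the free box $\La=\La_L$. The quantities $a_n$ and $\theta_n$ are those of the arboreal gas. Trees are identified with their vertex sets, and $\diam$ is the diameter in the supremum norm.

\begin{theorem}\label{thm:sumrule}
With $K=28+1536\beta$, we have for every $L$
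$$\E\sum_{T\text{ tree of }\omega}(\diam T)^2\leq K|\La|.$$
\end{theorem}

We begin with a forest version of Kirchhoff's laws. Fix $\psi:\La\to\mathbb R$, with energy $\mathcal E(\psi)=\sum_{xy}(\psi(y)-\psi(x))^2$, the sum being over edges of $\La$. Let $g$ be an antisymmetric function of pairs of disjoint sets of vertices, and put
$$\mathcal K(g)=\E\sum_{xy\in\omega}(\psi(y)-\psi(x))\,g(T_x,T_y),$$
where $T_x$ and $T_y$ are the trees of $x$ and $y$ once the edge $xy$ is removed. Each edge is counted once, and the summand does not depend on its orientation.

For vertices $a,b$, let $g_{ab}(T,T')=\one_{a\in T,\,b\in T'}-\one_{b\in T,\,a\in T'}$. Telescoping along the path from $a$ to $b$ gives
\begin{equation}\label{eq:telescope}
\mathcal K(g_{ab})=(\psi(b)-\psi(a))\,\P(a\cn b).
\end{equation}
We write $\sum_{T\sim T'}$ for the sum over unordered pairs of distinct trees of $\omega$ that are joined by an edge of $\La$.

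\begin{lemma}\label{lem:kirchhoff}
For every antisymmetric $g$,
$$\mathcal K(g)^2\leq\beta\,\mathcal E(\psi)\ \E\sum_{T\sim T'}g(T,T')^2.$$
\end{lemma}

\begin{proof}
Let $\eta=\sum_{ab}(\psi(b)-\psi(a))g_{ab}$, the sum being over edges of $\La$. Thus $\eta(T,T')$ is the sum of the increments of $\psi$ along the edges from $T$ to $T'$.

Removing the marked edge is a bijection from forests with a marked open edge to forests with a marked closed edge joining two distinct trees. It divides the weight by $\beta$. Therefore
$$\mathcal K(g)=\beta\,\E\sum_{T\sim T'}\eta(T,T')\,g(T,T').$$
Take $g=\eta$ and use \eqref{eq:telescope}:
$$\beta\,\E\sum_{T\sim T'}\eta(T,T')^2=\mathcal K(\eta)=\sum_{ab}(\psi(b)-\psi(a))^2\,\P(a\cn b)\leq\mathcal E(\psi).$$
The lemma follows from these two displays by Cauchy--Schwarz.
\end{proof}

As a first application, take $g=g_{ab}$ with $a\neq b$, and
$$\psi(x)=\min\Big\{1,\frac{\log(1+|x-a|)}{\log(1+|b-a|)}\Big\}.$$
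Then $\sum_{T\sim T'}g^2\leq1$ and $\mathcal E(\psi)\leq C/\log(1+|b-a|)$ for an absolute constant $C$. Hence, uniformly in $L$,
\begin{equation}\label{eq:MW}
\P(a\cn b)\leq\tau(b-a),\qquad\text{where }\ \tau(y)=\min\Big\{1,\sqrt{C\beta/\log(1+|y|)}\Big\},\quad\tau(0)=1.
\end{equation}
This is a weak form of the Mermin--Wagner theorem of \cite{BCHS}.

\begin{proof}[Proof of Theorem~\ref{thm:sumrule}]
Let $\psi$ be the first coordinate, so that $\mathcal E(\psi)\leq|\La|$. For a set $U$, let $a(U)$ and $b(U)$ be its smallest and largest elements in lexicographic order, and let $w(U)=\psi(b(U))-\psi(a(U))$ be its width. With $U=T\cup T'$, define
$$g(T,T')=g_{a(U)b(U)}(T,T')\ \min\{w(T),w(T'),w(U)/4\}\ \one_{w(U)\geq8}.$$
Put $X=\E\sum_Tw(T)^2$.

\paragraph{Lower bound on $\mathcal K(g)$.}
Let $U$ be a tree of width $w\geq8$, and let $x_0,\dots,x_m$ be the path in $U$ from $a=a(U)$ to $b=b(U)$. Removing $x_{j-1}x_j$ leaves trees $T_j\ni a$ and $T_j'\ni b$. The contribution of $U$ to the sum defining $\mathcal K(g)$ is
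$$\int_0^{w/4}\sum_{j\in J_s}\big(\psi(x_j)-\psi(x_{j-1})\big)\,ds,\qquad J_s=\{j:w(T_j)>s,\ w(T'_j)>s\}.$$
The trees $T_j$ increase with $j$ and the trees $T'_j$ decrease, so $J_s$ is an interval $[j_1,j_2]$. For $s<w/4$ it is non-empty, since it contains any step at which $\psi-\psi(a)$ passes from $\lfloor w/2\rfloor$ to $\lfloor w/2\rfloor+1$.

Either $j_1=1$, or $x_{j_1-1}$ is adjacent to the tree $T_{j_1-1}$, which contains $a$ and has width at most $s$. In both cases $\psi(x_{j_1-1})\leq\psi(a)+s+1$. Symmetrically, $\psi(x_{j_2})\geq\psi(b)-s-1$. The inner sum telescopes to at least $w-2s-2\geq w/4$, so $U$ contributes at least $w^2/16$.

Trees of width at most $7$ contribute nothing, and they satisfy $w(T)^2\leq7|T|$. Consequently
$$16\,\mathcal K(g)\geq X-7|\La|.$$

\paragraph{Upper bound by planarity.}
For $s>0$, the trees of width greater than $s$, with the relation $\sim$, form a simple planar graph. This graph has at most three times as many edges as vertices. Integrating against $2s\,ds$,
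$$\sum_{T\sim T'}g(T,T')^2\leq\sum_{T\sim T'}\min\{w(T),w(T')\}^2\leq3\sum_Tw(T)^2.$$

\paragraph{Conclusion of the proof.}
Lemma~\ref{lem:kirchhoff} now gives
$$X\leq7|\La|+16\sqrt{3\beta|\La|X}\leq7|\La|+X/2+384\beta|\La|,$$
that is, $X\leq(14+768\beta)|\La|$. The same bound holds for heights, and the diameter is the larger of the width and the height.
\end{proof}

\begin{proposition}\label{prop:an}
For every $\beta$, the arboreal gas satisfies $\liminf_na_n=0$.
\end{proposition}

\begin{proof}
We first show that large trees occupy a small volume. Tile the plane by squares $Q$ of $R\times R$ vertices. A tree of diameter $d\geq R$ meets at most $9d^2/R^2$ of them. Apply Cauchy--Schwarz over the pairs $(T,Q)$ that intersect, and then Theorem~\ref{thm:sumrule} and \eqref{eq:MW}:
$$\E\sum_{\diam T\geq R}|T|\leq\Big(\frac{9K|\La|}{R^2}\Big)^{1/2}\Big(\E\sum_{T,Q}|T\cap Q|^2\Big)^{1/2}\leq\ep(R)|\La|,$$
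where
$$\ep(R)^2=\frac{9K}{R^2}\sum_{y\in\La_R}\tau(y).$$
Note that $\ep(R)$ does not depend on $L$ and tends to $0$. Choose $n_1<n_2<\cdots$ with $9n_i^2\,\ep(n_{i+1})\leq2^{-i}$.

Let $x\in\La_{L-2n}$. Lemma~\ref{lem:three}(c), with $A=\La\setminus\La_{2n-1}(x)$ and $B=\La_n(x)$, shows that with probability at least $a_n$ some tree of diameter at least $n$ meets $\La_n(x)$. A tree $T$ of diameter $d\geq n$ meets $\La_n(x)$ for at most $\min\{16d^2,9n^2|T|\}$ values of $x$. Summing over $x$ with $n=n_i$, we get
$$a_{n_i}|\La_{L-2n_i}|\leq16\,\E\sum_{n_i\leq\diam T<n_{i+1}}(\diam T)^2+2^{-i}|\La|.$$
Sum over $i\leq m$, apply Theorem~\ref{thm:sumrule}, divide by $|\La|$ and let $L\to\infty$. This gives $\sum_{i\leq m}a_{n_i}\leq16K+1$ for every $m$. Hence $a_{n_i}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
By Proposition~\ref{prop:an} and Lemma~\ref{lem:criterion}, $\theta_m$ decays exponentially. Lemma~\ref{lem:limit} then gives both assertions.
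\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:unique}}\label{sec:proofs}

We return to $0<q<1$. The main step is the following non-coexistence statement.

\begin{proposition}\label{prop:zhang}
For every $p\in(0,1)$, we have $\theta_\infty(p)\,\theta_\infty(p^\star)=0$.
\end{proposition}

Extend configurations on $\La_n$ to $\Z^2$ by closed edges. For $i\in\{0,1\}$, let $\mu^i_n$ be the average of the translates of $\phi^i_n$ by the vectors of $\La_n$. Let $\mu$ be a subsequential limit of $\mu_n^1$. It is translation-invariant and has finite energy.

\begin{lemma}\label{lem:average}
Along the same subsequence, $\mu^0_n\to\mu$.
\end{lemma}

\begin{proof}
Let $A$ be an event depending on finitely many edges, and let $f$ count its translates by vectors of $\La_n$ that occur. Switching one edge changes $f$ by a bounded amount. Also $\phi^1_n\leq q^{-8n}\phi^0_n$, since wiring the boundary takes at most $8n$ identifications. By \eqref{eq:conc}, for some $c=c(A)>0$ and every $\ep>0$,
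$$\phi^1_n\big(|f-\phi^0_n(f)|\geq\ep n^2\big)\leq2q^{-8n}e^{-c\ep^2n^2}\longrightarrow0.$$
As $0\leq f\leq|\La_n|$, it follows that $\mu_n^1(A)-\mu^0_n(A)\to0$.
\end{proof}

For $l<m$, write $\pi(l,m)=\pi_{\La_m}(\La_l,\partial\La_m)$.

\begin{lemma}\label{lem:transient}
If $\theta_\infty(p)>0$, then $\mu(0\cn\infty)>0$, and $\inf_{m>l}\pi(l,m)\to1$ as $l\to\infty$.
\end{lemma}

\begin{proof}
Let $\rho_l=\mu(0\cn\partial\La_l)$, which decreases to $\rho=\mu(0\cn\infty)$. By Theorem~\ref{thm:wiring}, $\phi^1_n(x\cn\partial\La_n)\geq\theta_{2n}$ for every $x\in\La_n$. Averaging over $x$ gives $\rho_l\geq\theta_\infty$, so $\rho>0$.

Fix $l<m$. By \eqref{eq:BK}, there is $y$ with $|y|>l+m$ and
$$b:=\mu(0\cn\infty,\ y\cn\infty)\geq\rho^2/2.$$
In a wired box containing $\La_m$ and $\La_l(y)$, condition on the edges inside $\La_l$ and on those with no endpoint in $\La_{m-1}$. This determines the event
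$$F=\{0\cn\partial\La_l,\ y\cn\partial\La_l(y)\},$$
which is necessary for a lattice path from $0$ to $y$. Since $\pi_G$ is non-decreasing in both sets, the conditional probability of $0\cn y$ is at most $\pi(l,m)$. Averaging over translates and passing to the limit,
$$b\leq\mu(0\cn y)\leq\pi(l,m)\,\mu(F)\leq\pi(l,m)\big(b+2(\rho_l-\rho)\big).$$
Therefore $\pi(l,m)\geq1-4(\rho_l-\rho)/\rho^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zhang}]
Assume that both factors are positive. Fix $\ep>0$ so small that $\delta:=q^{-1}(\ep/q)^{1/8}$ is less than $q/4$. By Lemma~\ref{lem:transient}, there is $l$ such that, for all $m>l$, we have $\pi(l,m)\geq1-\ep$ at parameter $p$ and $\pi(l-1,m)\geq1-\ep$ at parameter $p^\star$.

Let $E_l$ be the set of edges with both endpoints in $\La_l$. Let $I_1,I_2,I_3,I_4$ be the top, left, bottom and right sides of $\La_l$. Let $I_j^\star$ be the set of the $2l$ dual vertices that lie just outside $\La_l$ and face the edges along $I_j$. Let $\zeta$ be the event that the open edges of $E_l$ are exactly those along $I_1$ and $I_3$. By finite energy, $\mu(\zeta)>0$.

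\paragraph{The primal arms.}
Let $H$ be the wired box $\La_n$ with $E_l$ deleted, and let $r$ be its wired boundary. By rotation invariance and Lemma~\ref{lem:three}(b),
$$\sigma_H(r,I_1)^4\leq\sigma_H(r,I_1\cup I_2\cup I_3\cup I_4)\leq\frac{1-\pi(l,n)}q\leq\frac\ep q.$$
Given $\zeta$, the edges outside $E_l$ have law $\phi_{H'}$, where $H'=H/I_1/I_3$. Two identifications turn $H'$ into $H/(I_1\cup I_3\cup\{r\})$. By reflection invariance and Lemma~\ref{lem:three}(a),
$$\phi_{H'}(I_1\nc r)^2\leq\phi_{H'}(I_1\cup I_3\nc r)\leq q^{-2}\sigma_H(r,I_1\cup I_3)\leq q^{-2}\sigma_H(r,I_1)\leq\delta^2.$$
By Theorem~\ref{thm:wiring}, the bound $\phi_{H'}(I_1\nc r)\leq\delta$ persists in wired boxes around $\La_l$ that are not centred at the origin. We may thus average over translates and pass to the limit. This gives $\mu(I_j\nc\partial\La_m\mid\zeta)\leq\delta$ for $j=1,3$ and all $m>l$. Hence
\begin{equation}\label{eq:primalarms}
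\mu(I_j\nc\infty\mid\zeta)\leq\delta\qquad(j=1,3).
\end{equation}

\paragraph{The dual arms.}
The dual of $\phi^0_n$ is the measure with parameter $p^\star$ on a wired square centred at the origin. Let $H^\star$ be this graph with the edges dual to $E_l$ deleted, and let $r^\star$ be its wired boundary.

The deleted edges have both endpoints in the union of the four sets $I_j^\star$ and the faces of $\La_l$. This union contains a translate of $\La_{l-1}$. By monotonicity of $\sigma$, we therefore have $\sigma_{H^\star}(r^\star,\bigcup_jI^\star_j)\leq\ep/q$. The previous computation then shows that in $H^\star/I_2^\star/I_4^\star$, each of $I^\star_2$ and $I^\star_4$ fails to be connected to $r^\star$ with probability at most $\delta$. Again this persists for boxes that are not centred.

Given $\zeta$, the dual configuration off $E_l$ has law $\phi_{H^\star/(I_2^\star\cup I_4^\star)}$, which differs from the above by one identification. For $j=2,4$, let $B_j$ be the event that $I_j^\star$ is connected to infinity by dual-open edges not crossing $E_l$, where jumps within $I_2^\star$ and within $I_4^\star$ are allowed. Averaging the free measures and using Lemma~\ref{lem:average}, we obtain
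\begin{equation}\label{eq:dualarms}
\mu(B_j^c\mid\zeta)\leq\delta/q\qquad(j=2,4).
\end{equation}

\paragraph{Conclusion of the proof.}
By \eqref{eq:primalarms} and \eqref{eq:dualarms}, with positive $\mu$-probability $\zeta$, $B_2$ and $B_4$ occur while both $I_1$ and $I_3$ are connected to infinity. The infinite cluster is unique, so there is an open path from $I_1$ to $I_3$. Take a shortest one. It uses no edge of $E_l$. It meets $\La_l$ only at its endpoints, because a vertex of $I_2\cup I_4$ other than a corner has only one edge outside $E_l$.

Join the two endpoints to the origin by straight segments. The resulting simple closed curve separates $I_2^\star$ from $I_4^\star$, and no dual-open edge off $E_l$ crosses it. Whichever of the two sets lies inside can reach neither the other one nor infinity. This contradicts $B_2\cap B_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
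By Proposition~\ref{prop:zhang}, Lemma~\ref{lem:limit} applies at $p$ or at $p^\star$. By duality, the measures with planar boundary conditions converge at both parameters, to invariant limits that are dual to each other.

If $\theta_\infty(p)=0$, then $\phi_{p,q}(0\cn y)\leq\theta_{|y|}\to0$, and \eqref{eq:BK} forces $\theta(p)=0$. The same holds at $p^\star$. Hence $\theta(p)\theta(p^\star)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Since $p_{sd}^\star=p_{sd}$, Theorem~\ref{thm:unique} gives $\theta(p_{sd})=0$. It also shows that $\phi=\phi_{p_{sd},q}$ is self-dual and invariant under rotations and translations. So the rectangle $[0,n+1]\times[0,n]$ is crossed from left to right with probability $1/2$. A union bound over its left side gives
$$\sum_{x\in\partial\La_n}\phi(0\cn x)\geq\phi(0\cn\partial\La_n)\geq\frac1{2(n+1)}.$$
Summing over $n$, the susceptibility is infinite. In particular $p_{sd}$ is not sub-critical.

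(ii) Fix $B<\infty$, and regard $a_n$ as a continuous function of $(\beta,q)$, where $v=\beta q$. The sets $\{(\beta,q):a_n<1/36\}$ are open. By Proposition~\ref{prop:an}, they cover the compact set $[0,B]\times\{0\}$. They therefore cover $[0,B]\times[0,q_0]$ for some $q_0=q_0(B)>0$.

Let $0<q\leq q_0$. By Lemmas~\ref{lem:criterion} and~\ref{lem:limit}, every $p$ with $v\leq Bq$ is sub-critical. Thus
$$p_c^-(q)\geq\frac{Bq}{1+Bq}.$$
If $v\geq1/B$, then $v^\star=q/v\leq Bq$, so dual connection probabilities decay exponentially. By the Borel--Cantelli lemma, almost surely only finitely many dual-open circuits surround the origin. There is then an infinite open cluster, and $\theta(p)>0$ by translation invariance. Thus
$$p_c^+(q)\leq\frac1{1+B}.$$
As $B$ is arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BCHS} R.~Bauerschmidt, N.~Crawford, T.~Helmuth and A.~Swan, Random spanning forests and hyperbolic symmetry, \emph{Comm. Math. Phys.} 381 (2021), 1223--1261.

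\bibitem{BD} V.~Beffara and H.~Duminil-Copin, The self-dual point of the two-dimensional random-cluster model is critical for $q\geq1$, \emph{Probab. Theory Related Fields} 153 (2012), 511--542.

\bibitem{BFO} V.~Beffara, C.~Faipeur and T.~Oke, A new bound for the critical point of the FK model for $q<1$, arXiv:2512.16486.

\bibitem{BH} P.~Br\"and\'en and J.~Huh, Lorentzian polynomials, \emph{Ann. of Math.} 192 (2020), 821--891.

\bibitem{BK} R.~M.~Burton and M.~Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989), 501--505.

\bibitem{CR} J.-R.~Chazottes and F.~Redig, Relative entropy, Gaussian concentration and uniqueness of equilibrium states, \emph{Entropy} 24 (2022).

\bibitem{CGM} M.~Cryan, H.~Guo and G.~Mousa, Modified log-Sobolev inequalities for strongly log-concave distributions, \emph{Ann. Probab.} 49 (2021), 506--525.

\bibitem{FK} C.~M.~Fortuin and P.~W.~Kasteleyn, On the random-cluster model.~I, \emph{Physica} 57 (1972), 536--564.

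\bibitem{GL} A.~Glazman and P.~Lammers, Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models, \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{Grimmett} G.~Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{Kesten} H.~Kesten, \emph{Percolation Theory for Mathematicians}, Birkh\"auser, 1982.

\bibitem{KK} F.~R.~Klausen and N.~Kravitz, Half-plane non-coexistence without FKG, arXiv:2602.12261.

\bibitem{OAI} OpenAI, Self-dual random-cluster interfaces below one, preprint, September 2026, github.com/openai/math.

\bibitem{OAIOn} OpenAI, Exponential decay in two-dimensional classical $O(n)$ models, preprint, September 2026, github.com/openai/math.

\bibitem{tree} Random cluster model on locally tree-like graphs for all non-negative $q,w$, preprint, December 2026, arXiv:2612.19358.

\bibitem{SS} A.~D.~Scott and A.~D.~Sokal, The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma, \emph{J. Stat. Phys.} 118 (2005), 1151--1261.

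\bibitem{Shearer} J.~B.~Shearer, On a problem of Spencer, \emph{Combinatorica} 5 (1985), 241--245.

\end{thebibliography}
\end{document}
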